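\documentclass[11pt,leqno]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\var}{\operatorname{var}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\dG}{d_{\mathcal N}}
\title{\large\textbf{A CENTRAL LIMIT THEOREM FOR $\nabla\phi$ INTERFACE MODELS\\ ON ARBITRARY GRAPHS AND SCALING LIMITS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
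\begin{document}
\maketitle

\begin{abstract}
\noindent We study gradient Gibbs measures with uniformly convex potentials on an arbitrary graph and, more generally, products of uniformly log-concave laws conditioned on an arbitrary affine subspace. We prove a dimension-free central limit theorem for these measures: a linear statistic is close to Gaussian as soon as no single coordinate has a sizeable covariance with it. Every linear statistic is close to the independent sum of a Gaussian variable and a combination of boundedly many coordinates. No ergodicity, symmetry or regularity theory is involved. On graphs we obtain criteria in terms of resistances and capacities alone. We then show that the anharmonic crystal on the Sierpi\'nski carpet converges to the Gaussian free field of the carpet, which carries the theorem of Naddaf and Spencer to an infinitely ramified fractal.
\end{abstract}

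\section{Introduction}

The study of anharmonic gradient fields goes back to Brascamp, Lebowitz and Lieb \cite{BLL}. Naddaf and Spencer \cite{NS} proved that on $\Z^d$ their large-scale fluctuations are those of a free field. This result has been extended to the dynamics \cite{GOS}, to bounded domains \cite{Mil}, to some non-convex potentials \cite{BS} and to single heights in dimension two \cite{Wu}, and quantitative tools were developed in \cite{AW,AD}. Deuschel and Rodriguez \cite{DR} found a Ray--Knight identity for these fields and proved convergence of their Wick square on $\Z^3$. They thereby exhibited the classical Gaussian identity as a limit of anharmonic ones.

These limit theorems rest on homogenization. That method delivers Gaussianity and the covariance together, but it needs the translation group of $\Z^d$ or Euclidean regularity theory. The free field and its isomorphism theorems, by contrast, live on every graph. In this article we ask whether the free field is universal in that generality. We find that Gaussianity has nothing to do with the lattice: it comes from the product structure of the Hamiltonian alone.

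Our main results are Theorems~\ref{T:clt}, \ref{T:graph} and~\ref{T:carpet} below, and we describe them in turn. Let $I$ be a finite set, $H\subset\R^I$ any linear subspace, and
\begin{equation}\label{e:mu}
\mu(d\eta)\ \propto\ \exp\Big\{-\sum_{i\in I}U_i(\eta_i)\Big\}\,d\eta,\qquad\eta\in H.
\end{equation}
We assume throughout that for some $\lambda,\alpha\in(0,1]$ and $M<\infty$,
\begin{equation}\label{e:U}
U_i\in C^2(\R),\qquad\lambda\le U_i''\le1,\qquad|U_i''(s)-U_i''(t)|\le M|s-t|^\alpha .
\end{equation}
Up to rescaling these are the assumptions of \cite{DR}, except that the potentials may differ from one another and need not be even. Affine subspaces are therefore covered too.

The principal example is the interface model on a finite connected graph $\cG=(V,\mathsf E)$, with arbitrarily oriented edges and boundary values $\xi$ on a non-empty set $Z\subset V$:
\begin{equation}\label{e:graph}
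\mu^\xi(d\varphi)\ \propto\ \exp\Big\{-\sum_{e\in\mathsf E}U_e(\nabla_e\varphi)\Big\}\prod_{x\notin Z}d\varphi_x,\qquad\varphi=\xi\text{ on }Z .
\end{equation}
Here $I=\mathsf E$, the space $H$ consists of the gradients of functions vanishing on $Z$, and $\eta=\nabla(\varphi-\xi)$ for some extension of $\xi$ to $V$. Any other Hamiltonian which is a sum of such potentials evaluated at linear forms fits \eqref{e:mu} as well. This includes elastic networks, higher-order interfaces and non-compact gauge fields.

For a random variable $F$, let $\dG(F)$ be the total variation distance between $F$ and a Gaussian variable with the same mean and variance. For $0<\delta<1$ put
\begin{equation}\label{e:omega}
\omega(\delta)=\delta^{c}\quad\text{if }\alpha=1,\qquad\omega(\delta)=e^{-c\sqrt{\log(1/\delta)}}\quad\text{if }\alpha<1,
\end{equation}
and let $\omega(0)=0$ and $\omega(\delta)=1$ for $\delta\ge1$. We prove in Theorem~\ref{T:clt} that for every non-constant linear $F$,
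\begin{equation}\label{e:intro1}
\dG(F)\le C\,\omega\Big(\max_{i\in I}\frac{|\cov(\eta_i,F)|}{\sqrt{\var F}}\Big),
\end{equation}
with $c,C$ depending only on $\lambda,\alpha,M$. For $H=\R^I$ the condition is that of Lindeberg and Feller. The point of \eqref{e:intro1} is that the constraints defining $H$ may be arbitrary in number and form, and that the contrast $1/\lambda$ need not be small. The theorem also covers non-linear $F$. Moreover, influential coordinates are the only obstruction to normality: after boundedly many of them are split off, the rest of $F$ is nearly Gaussian and independent (Theorem~\ref{T:structure}).

On graphs, the covariances in \eqref{e:intro1} can be bounded by classical potential theory (Theorem~\ref{T:graph}). For instance, on any graph and with any boundary values, the average $\varphi_A$ of the field against the harmonic measure of a set $A$ satisfies
\begin{equation}\label{e:intro2}
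\dG(\varphi_A)\le C\,\omega\big(\capa(A)\wedge\capa(A)^{-1}\big).
\end{equation}
Small capacity is the recurrent situation, and includes the height at any point of large resistance to the boundary. Large capacity is the transient one. We also show that squares of the field are normal whenever they are so for the free field (Corollary~\ref{C:squares}). This applies to $\Z^d$, $d\ge4$, the range not covered by \cite{DR}.

With Gaussianity available in advance, a scaling limit can be identified by structural arguments. We do so in Theorem~\ref{T:carpet} for the Sierpi\'nski carpet, which has no translations and cannot be decimated: for every even potential satisfying \eqref{e:U},
\begin{equation}\label{e:intro3}
\text{the rescaled field converges to the Gaussian free field on the carpet.}
\end{equation}
We know of no earlier scaling limit for an anharmonic crystal on such a space. (For random \emph{harmonic} networks on finitely ramified fractals, see \cite{KK}.) As a consequence, the Ray--Knight functional of \cite{DR} converges to that of Brownian motion on the carpet.

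Let us sketch the proof of \eqref{e:intro1}. As in the second-order Poincar\'e inequalities of \cite{Cha,NPR}, one has to show that a Stein kernel is nearly constant. In stochastic homogenization this is done with gradient estimates for Green's functions \cite{Nol,GM}. Such estimates, like that of Meyers \cite{Mey}, rely on $\ell^p$-bounds for the projection onto gradients, and the projection onto a general $H$ has none. Our substitute is the following observation. The projection does contract the \emph{Schatten $4$-norm of the Jacobian} of a random vector field, and for a \emph{centered} field this norm dominates the $\ell^4$-norm. We therefore expand the Helffer--Sj\"ostrand field \cite{HS} around its mean, centering at each step as in Bourgain's series \cite{Bou}. The terms decay geometrically in $L^2$ and grow at most geometrically in the Schatten norm, and we interpolate between the two bounds. Unlike the central limit theorem for convex bodies \cite{Kla}, which concerns most directions, the result applies to a given one.

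The article is organized as follows. Section~\ref{s:prelim} contains the key estimate, and Section~\ref{s:clt} the central limit theorem. Section~\ref{s:graph} treats graphs. In Section~\ref{s:carpet} we state the scaling limit, which is prepared in Section~\ref{s:prep} and proved in Section~\ref{s:end}. Constants $c,C$ may change from line to line and depend on $\lambda,\alpha,M$ unless otherwise indicated. This applies to the constant in \eqref{e:omega} too, so that $\omega(C\delta^\beta)$, for fixed $\beta>0$, may be replaced by $C\omega(\delta)$.

\section{Preliminaries and delocalization}\label{s:prelim}

We write $\E$ for expectation under $\mu$, $D$ for differentiation along $H$, and $\Pi$ for the orthogonal projection onto $H$. Let $a=a(\eta)$ be the diagonal matrix with entries $U_i''(\eta_i)$. By \cite{BL,Caf}, functions $h:H\to\R$ satisfy
\begin{equation}\label{e:BL}
\var h\le\lambda^{-1}\E|Dh|^2,\qquad\E|h-\E h|\le C\,\E|Dh|,
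\end{equation}
and $1$-Lipschitz functions are sub-Gaussian with variance parameter $1/\lambda$.

Let $-\cL$ be the generator of the Langevin diffusion $(\eta_t)$ on $H$ associated with $\mu$. Let $\cR=(1+\cL)^{-1}$, which is a Markov operator preserving $\mu$. Both act on vector fields componentwise. Given $F\in C^2(H)$ with bounded second derivatives, the Helffer--Sj\"ostrand field $u=u_F\in L^2(\mu;H)$ is the solution of
\begin{equation}\label{e:HS}
(\cL+\Pi a)u=DF,\qquad\text{and it satisfies}\qquad\cov(F,h)=\E\langle u,Dh\rangle
\end{equation}
for all $h\in H^1(\mu)$; see \cite{HS,NS}. Taking $h$ linear shows that
\begin{equation}\label{e:mean}
\bar u:=\E u=\big(\cov(\eta_i,F)\big)_{i\in I}.
\end{equation}
For $g:H\to\R^I$ we use the norms
\[
\|g\|_2^2=\E|g|^2,\qquad\|g\|_4^4=\E\sum_ig_i^4,\qquad[g]^4=\E\|Dg\|_{S_4}^4,
\]
where $\|\cdot\|_{S_p}$ is the $\ell^p$-norm of the singular values. Since $\cL+\Pi a\ge\lambda$, we have $\|u\|_2\le\lambda^{-1}\|DF\|_2$. The Cauchy--Schwarz inequality for the quadratic form of $\cL+\Pi a$ gives
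\begin{equation}\label{e:lower}
\var F\ge\frac{\|DF\|_2^4}{\|DF\|_2^2+\E\|D^2F\|_{S_2}^2}.
\end{equation}
In particular, for $F=\langle f,\eta\rangle$ with $f\in H$,
\begin{equation}\label{e:lin}
|f|^2\le\var F\le\lambda^{-1}|f|^2,\qquad\|\bar u\|_4^2\le\lambda^{-1}|f|\max_i|\bar u_i|.
\end{equation}

All fields to which $[\,\cdot\,]$ is applied below are $C^1$, with derivatives of polynomial growth. This class is stable under the operations of the next lemma.

\begin{lem}[$g:H\to\R^I$]\label{L:schatten}\hfill
\begin{enumerate}
\item[(i)] $[\Pi g]\le[g]$ and $[\cR g]\le[g]$.
\item[(ii)] If $\beta$ is diagonal with $C^1$ entries $\beta_i(\eta_i)$, where $|\beta_i|\le1$ and $|\beta_i'|\le B$, then $[\beta g]\le B\|g\|_4+[g]$.
\item[(iii)] If $\E g=0$, then $\|g\|_4\le C[g]$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Schatten norms do not increase under composition with contractions, which settles the case of $\Pi$. The derivative $J_t$ of $\eta_t$ with respect to $\eta_0$ solves $\dot J_t=-\Pi a(\eta_t)J_t$, so it is a contraction of $H$. Since
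\[
D\cR g(\eta)=\int_0^\infty e^{-t}\,\E_\eta[Dg(\eta_t)J_t]\,dt,
\]
we get $\|D\cR g\|_{S_4}\le\cR\|Dg\|_{S_4}$. Finally, $\cR$ is a contraction of $L^4(\mu)$.

(ii) The Jacobian of $\beta g$ is $\beta Dg$ plus the restriction to $H$ of the diagonal matrix with entries $\beta_i'g_i$.

(iii) For a centered scalar function $h$, \eqref{e:BL} gives
\[
\E h^4=\var(h^2)+(\E h^2)^2\le4\lambda^{-1}(\E h^4)^{1/2}(\E|Dh|^4)^{1/2}+\lambda^{-2}\E|Dh|^4,
\]
whence $\E h^4\le C\,\E|Dh|^4$. Apply this to each $g_i$. The numbers $|Dg_i|^2$ are the diagonal entries of $Dg\,Dg^{T}$, so that $\sum_i|Dg_i|^4\le\|Dg\,Dg^T\|_{S_2}^2=\|Dg\|_{S_4}^4$.
\end{proof}

The following is the key estimate. It says that if the mean of $u$ is spread over many coordinates, then $u$ varies slowly in every direction, up to a small error.

\begin{prop}\label{P:key}
Suppose that $\|DF\|_2\le m$ and $\|\bar u\|_4+[DF]\le\delta m$. Then each of the fields $u$ and $au$ can be written as $v+r$ with
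\begin{equation}\label{e:key}
[v]+\|r\|_2\le C\omega(\delta)\,m .
\end{equation}
\end{prop}

\begin{proof}
We may assume that $\lambda\le\frac12$, and that $\delta>0$ is small, since otherwise $v=0$ will do. Let $q=1-\lambda$ and $b=1-a$, so that $0\le b\le q$, and let $Qg=g-\E g$. Equation \eqref{e:HS} reads $u=\cR(DF+\Pi bu)$. Hence $\chi=u-\bar u$ satisfies
\[
\chi=Q\cR DF+T\bar u+T\chi,\qquad T=Q\cR\Pi b .
\]

Fix $n\ge1$ and mollify the entries of $b$ at scale $q^{n/\alpha}$. By \eqref{e:U}, the resulting matrix $\tilde b$ satisfies
\[
0\le\tilde b\le q,\qquad|b_i-\tilde b_i|\le Cq^n,\qquad|\tilde b_i'|\le B:=Cq^{-n(1-\alpha)/\alpha},
\]
where we take $B\ge1$. Let $\tilde T=Q\cR\Pi\tilde b$, with $\cR$ unchanged, and let $g=Q\cR DF+\tilde T\bar u$. Then $\chi=g+(T-\tilde T)u+\tilde T\chi$. Iterating this identity $n$ times yields $u=v+r$, where
\[
v=\bar u+\sum_{k<n}\tilde T^kg,\qquad r=\tilde T^n\chi+\sum_{k<n}\tilde T^k(T-\tilde T)u .
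\]
On $L^2$ we have $\|\tilde T\|\le q$ and $\|T-\tilde T\|\le Cq^n$. Therefore $\|r\|_2\le Cq^nm$ and $\|v\|_2\le Cm$.

By Lemma~\ref{L:schatten}, (i) and (ii), $[g]\le[DF]+B\|\bar u\|_4\le B\delta m$. Each field $\tilde T^kg$ is centered, so all three parts of the lemma apply and give
\[
[\tilde T^{k+1}g]\le B\|\tilde T^kg\|_4+[\tilde T^kg]\le CB\,[\tilde T^kg].
\]
Summing over $k$ and using (iii) once more, we obtain $[v]+\|v\|_4\le(CB)^n\delta m$.

For $au$ we write
\[
au=(1-\tilde b)v+\big(ar+(\tilde b-b)v\big).
\]
The second term has $L^2$-norm at most $Cq^nm$, and $[(1-\tilde b)v]\le(CB)^{n+1}\delta m$ by (ii).

In both cases the left side of \eqref{e:key} is thus at most
\[
\big(e^{Cn+C(1-\alpha)n^2}\delta+Cq^n\big)m .
\]
Take the largest $n$ for which the exponential does not exceed $\delta^{-1/2}$. Then $n\ge c\log(1/\delta)$ if $\alpha=1$, and $n\ge c\sqrt{\log(1/\delta)}$ if $\alpha<1$. The claim follows.
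\end{proof}

\begin{cor}\label{C:conc}
Under the assumptions of Proposition~\ref{P:key}, for all $s\in\R^I$,
\begin{gather}
\var\langle u,s\rangle+\var\langle au,s\rangle\le C\omega(\delta)^2m^2|s|^2,\label{e:weak}\\
\E\big|\langle u,DF\rangle-\var F\big|\le C\omega(\delta)m^2.\label{e:stein}
\end{gather}
\end{cor}

\begin{proof}
Use the decomposition $v+r$, and recall that the $S_4$-norm dominates the operator norm. Since $|D\langle v,s\rangle|\le\|Dv\|_{S_4}|s|$, the first inequality in \eqref{e:BL} gives \eqref{e:weak}.

For \eqref{e:stein} we may assume $\delta\le1$. By \eqref{e:HS}, $\langle u,DF\rangle$ has mean $\var F$. The term $r$ contributes at most $2\|r\|_2m$. By the second inequality in \eqref{e:BL}, the term $v$ contributes at most
\[
C\,\E|D\langle v,DF\rangle|\le C\big([v]\,m+[DF]\,\|v\|_2\big)\le C\omega(\delta)m^2.\qedhere
\]
\end{proof}

\section{A central limit theorem}\label{s:clt}

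We can now prove the first main result.

\begin{thm}[Central limit theorem]\label{T:clt}
Assume \eqref{e:U}. For every subspace $H\subset\R^I$ and every non-constant $F\in C^2(H)$ with bounded second derivatives,
\begin{equation}\label{e:clt}
\dG(F)\le C\,\frac{\E|DF|^2}{\var F}\;\omega\Bigg(\frac{\big(\sum_i\cov(\eta_i,F)^4\big)^{1/4}+\big(\E\|D^2F\|_{S_4}^4\big)^{1/4}}{(\E|DF|^2)^{1/2}}\Bigg).
\end{equation}
In particular, \eqref{e:intro1} holds for linear $F$.
\end{thm}

\begin{proof}
Let $\tau=\langle u,DF\rangle$. By \eqref{e:HS}, $\E[(F-\E F)h(F)]=\E[\tau h'(F)]$ for every $h\in C^1(\R)$ with bounded derivative. Stein's method (see \cite{Cha}) turns this identity into the bound
\[
\dG(F)\le\frac{2\,\E|\tau-\var F|}{\var F}.
\]
Now \eqref{e:clt} follows from \eqref{e:mean} and \eqref{e:stein} with $m=\|DF\|_2$. For linear $F$, use \eqref{e:lin}.
\end{proof}

The next result describes all linear statistics, Gaussian or not.

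\begin{thm}[$F$ linear, $\sigma^2=\var F$, $0<\varepsilon<1$]\label{T:structure}
There are a linear combination $F_1$ of at most $1/(\lambda\varepsilon^2)$ coordinates $\eta_i$, and a Gaussian variable $Y$ independent of $\eta$, such that for all $h\in C^2(\R)$,
\begin{equation}\label{e:structure}
\big|\E h(F)-\E h(F_1+Y)\big|\le C\omega(\varepsilon)\,\sigma^2\|h''\|_\infty .
\end{equation}
\end{thm}

\begin{proof}
Constants can be absorbed in $Y$, so we center $F$ and the $\eta_i$. We use an energy increment argument in the style of \cite{FK}. Given $S\subset I$, initially empty, let $F_1$ be the projection of $F$ in $L^2(\mu)$ onto the span of $(\eta_i)_{i\in S}$, and let $F_2=F-F_1$. If $|\cov(\eta_i,F_2)|>\varepsilon\sigma$ for some $i$, add $i$ to $S$. Since $\var\eta_i\le1/\lambda$, this lowers $\var F_2$ by at least $\lambda\varepsilon^2\sigma^2$. The procedure therefore stops with $|S|\le1/(\lambda\varepsilon^2)$.

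Let $f_j=DF_j$ and $u=u_{F_2}$. By \eqref{e:lin}, $|f_j|\le\sigma$, and Proposition~\ref{P:key} applies to $F_2$ with $m=\sigma$ and $\delta=C\sqrt\varepsilon$. Also $\langle\bar u,f_1\rangle=\cov(F_1,F_2)=0$ and $\langle\bar u,f_2\rangle=\var F_2$.

Let $Y$ be centered with the variance of $F_2$, and put $X_t=F_1+\sqrt tF_2+\sqrt{1-t}\,Y$. By \eqref{e:HS} and Gaussian integration by parts,
\[
\frac d{dt}\E h(X_t)=\frac1{2\sqrt t}\,\E\big[h''(X_t)\,\langle u-\bar u,f_1+\sqrt tf_2\rangle\big].
\]
Apply \eqref{e:weak} and integrate over $t\in(0,1)$.
\end{proof}

To identify scaling limits we will also need to know that the variance of a delocalized statistic is stable. For $s\in\R^I$, let $\mu_s$ be the measure \eqref{e:mu} with potentials $U_i(\,\cdot+s_i)$.

\begin{lem}[$F=\langle f,\eta\rangle$, $f\in H$]\label{L:stable}
If $\max_i|\cov_{\mu_s}(\eta_i,F)|\le\delta|f|$ for all $s$, then
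\[
|\var_{\mu_s}F-\var_{\mu_0}F|\le C\omega(\delta)\,|f|^2\,|s|\qquad\text{for all }s\in\R^I.
\]
\end{lem}

\begin{proof}
Work under $\mu_{ts}$, $0\le t\le1$. Let $X=\sum_is_iU_i'(\eta_i+ts_i)$, so that $DX=\Pi as$ and $\var X\le|s|^2/\lambda$. Denote centering by a hat. By \eqref{e:HS} with $h=\hat F\hat X$,
\[
-\frac d{dt}\var F=\E[\hat F^2\hat X]=\cov\big(\langle u,f\rangle,X\big)+\cov\big(\langle au,s\rangle,F\big).
\]
Both terms are at most $C\omega(\delta)|f|^2|s|$ in absolute value, by \eqref{e:lin} and \eqref{e:weak}.
\end{proof}

\begin{rmk}\hfill
\begin{enumerate}
\item[(1)] A uniform modulus of continuity for $U_i''$ cannot be dispensed with. Take for $H$ the diagonal of $\R^n$, and $U_i(t)=n^{-1}W(\sqrt n\,t)$. Then $F=\sqrt n\,\eta_1$ has covariance $O(n^{-1/2})$ with each coordinate, yet its density is proportional to $e^{-W}$.
\item[(2)] We do not claim that the rate $\omega$ is optimal. Both ellipticity bounds are used in the expansion, so degenerate and non-convex potentials are not covered.
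\end{enumerate}
\end{rmk}

\section{Potential theory and heights on graphs}\label{s:graph}

We turn to the model \eqref{e:graph}. Let $G=(\nabla^*\nabla)^{-1}$ be the Green's function of $\cG$, with unit conductances and zero boundary condition on $Z$. For $A\subset V\setminus Z$, the equilibrium measure $e_A\ge0$ is supported on $A$ and satisfies $Ge_A=1$ there. Its mass is
\[
\capa(A)=\min\{|\nabla h|^2:\ h\ge1\text{ on }A,\ h=0\text{ on }Z\}.
\]
For non-zero $f:V\setminus Z\to\R$, the statistic $F=\langle f,\varphi\rangle$ is an affine function of $\eta$, with $DF=\nabla Gf$. We set
\[
m=|DF|=\langle f,Gf\rangle^{1/2},\qquad\kappa=\|G|f|\|_\infty .
\]

\begin{thm}[Any graph, any boundary values]\label{T:graph}
Under $\mu^\xi$, one has $m^2\le\var F\le m^2/\lambda$ and
\begin{equation}\label{e:graphclt}
\dG(F)\le C\,\omega\Big(\frac{\|f\|_1\wedge\kappa}{m}\Big).
\end{equation}
\end{thm}

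For $f=e_A$ we have $\|f\|_1=m^2=\capa(A)$ and $\kappa=1$, which gives \eqref{e:intro2}. The exception at capacity of order one is real, as a single edge shows. In view of \eqref{e:lin} and \eqref{e:intro1}, the theorem follows from the next lemma.

\begin{lem}[$e\in\mathsf E$]\label{L:dipole}
$|\cov(\nabla_e\varphi,F)|\le\min\big\{\lambda^{-1}\|f\|_1,\ C\kappa\,(1+\log_+(m/\kappa))\big\}$.
\end{lem}

\begin{proof}
Identify $Z$ to one vertex $o$, absorbing the boundary values in the potentials. For any vertex $p$, the log-density of $(\varphi_x-\varphi_p)_{x\ne p}$ has non-negative mixed second derivatives. Thus
\begin{equation}\label{e:FKG}
(\varphi_x-\varphi_p)_{x\ne p}\text{ satisfies the FKG lattice condition.}
\end{equation}
Let $\nabla_e\varphi=\varphi_{p'}-\varphi_p$ and $h(x)=\cov(\nabla_e\varphi,\varphi_x)$. Applying \eqref{e:FKG} at $p$ and at $p'$ gives $h(p)\le h(x)\le h(p')$ for all $x$. Since $h(o)=0$ and $h(p')-h(p)=\var(\nabla_e\varphi)\le1/\lambda$, the first bound follows.

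For the second bound we use the Helffer--Sj\"ostrand formula in the coordinates $(\varphi_x)_{x\notin Z}$, with the corresponding Langevin generator $-\cL'$. It reads $\cov(\nabla_e\varphi,F)=\E\langle f,w\rangle$, where $w=w(x,\varphi)$ vanishes on $Z$ and solves
\[
(\cL'+\nabla^*a\nabla)w=\delta_{p'}-\delta_p\qquad\text{off }Z.
\]
Test this equation with the truncation $w_s=(w\wedge s)\vee(-s)$. The contribution of $\cL'$ is non-negative, so $\lambda\,\E|\nabla w_s|^2\le\E\nabla_ew_s$. Consequently,
\[
\E|\nabla w_s|^2\le\min\{2s/\lambda,\ \lambda^{-2}\}.
\]
Every $A\subset V\setminus Z$ satisfies $\sum_{x\in A}|f(x)|\le\langle|f|,Ge_A\rangle\le\kappa\capa(A)$. For $A=\{|w|>s\}$ we have $\capa(A)\le s^{-2}|\nabla w_s|^2$. Hence, for any $t>0$,
\begin{align*}
|\E\langle f,w\rangle|&\le\E|\langle f,w_t\rangle|+\int_t^\infty\E\sum_x|f(x)|\,1_{\{|w(x)|>s\}}\,ds\\
&\le Cm\sqrt t+C\kappa\int_t^\infty\min\{s^{-1},s^{-2}\}\,ds .
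\end{align*}
Choose $t=(\kappa/m)^2$.
\end{proof}

On sufficiently transient graphs, the criterion takes the classical form of a negligibility condition on the weights.

\begin{cor}[$f\ge0$]\label{C:transient}
Suppose that $\capa(A)\ge c_0|A|^\beta$ for some $c_0,\beta>0$ and all $A\subset V\setminus Z$. Then $\dG(F)\le C\omega(\|f\|_\infty/m)$, with constants depending also on $c_0$ and $\beta$.
\end{cor}

\begin{proof}
Let $A=\{Gf>\kappa/2\}$, so that $\capa(A)\le4m^2/\kappa^2$. The maximum principle gives $Gf\le\kappa/2+G(f1_A)$. Since $G(x,y)\le G(x,x)\le1/c_0$, it follows that $\kappa/2\le\|f\|_\infty|A|/c_0$. Together these bounds yield $(\kappa/m)^{2+\beta}\le C(\|f\|_\infty/m)^\beta$, and \eqref{e:graphclt} applies.
\end{proof}

By the Sobolev inequality, the hypothesis holds with $\beta=1/3$, uniformly over the finite subsets of any transient vertex-transitive graph; see \cite[\S\S4--5]{Woe}. On such a graph the sum of the heights over \emph{any} large finite set is therefore close to Gaussian.

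\begin{cor}[$U_e$ even, $\xi=0$]\label{C:squares}
Let $W:V\setminus Z\to\R$ be non-zero and $\mathsf K=G^{1/2}WG^{1/2}$. Then
\[
\dG\Big(\sum_xW(x)\varphi_x^2\Big)\le C\,\omega\big(\|\mathsf K\|_{\rm op}/\|\mathsf K\|_{S_2}\big).
\]
\end{cor}

\begin{proof}
Call the sum $F$. Its Hessian on $H$ is constant and unitarily equivalent to $2\mathsf K$. By symmetry, $\E DF=0$ and $\cov(\eta_i,F)=0$. Then \eqref{e:lin} gives $\E|DF|^2\ge4\|\mathsf K\|_{S_2}^2$, and \eqref{e:lower} gives $\var F\ge\frac12\E|DF|^2$. Apply \eqref{e:clt}, using $\|\mathsf K\|_{S_4}^2\le\|\mathsf K\|_{\rm op}\|\mathsf K\|_{S_2}$.
\end{proof}

For a smooth weight at scale $N$ in the bulk of a box of $\Z^d$, one has $\|\mathsf K\|_{\rm op}\le CN^2$, whereas $\|\mathsf K\|_{S_2}^2$ is of order $N^4\log N$ if $d=4$ and $N^d$ if $d\ge5$. The non-Gaussian limit found in \cite{DR} for $d=3$ thus gives way to normal fluctuations for $d\ge4$.

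We close this section by showing that limits of heights are not merely Gaussian, but are themselves free fields. We use the following fact \cite[Proposition~2]{CS}:
\begin{equation}\label{e:dens}
\parbox{11.5cm}{if log-concave laws on $\R^k$ converge weakly to a non-degenerate Gaussian law, then their densities converge pointwise and are eventually dominated by a single function $Ce^{-c|t|}$.}
\end{equation}

\begin{prop}\label{P:gff}
Consider any sequence of models \eqref{e:graph} satisfying \eqref{e:U} with fixed constants, with Green's functions $G_n$ and marked vertices $x_1^n,\dots,x_k^n$. Suppose that $r_n\to\infty$ and that $(G_n(x_i^n,x_j^n)/r_n)_{i,j}$ converges to a positive definite matrix. Then the vectors $r_n^{-1/2}(\varphi_{x_i^n}-\E\varphi_{x_i^n})_{i\le k}$ are tight, and every limit has a density proportional to
\begin{equation}\label{e:network}
\exp\Big\{-\frac12\sum_{0\le i<j\le k}c_{ij}(t_i-t_j)^2\Big\},\qquad\text{where }t_0=0\text{ and all }c_{ij}\ge0 .
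\end{equation}
\end{prop}

\begin{proof}
Apply Theorem~\ref{T:graph} to fixed linear combinations of the marked heights, for which $\|f\|_1/m\to0$. This gives tightness, and shows that every limit is a non-degenerate centered Gaussian vector. Its density has the form \eqref{e:network} with real coefficients $c_{ij}$.

Log-concavity passes to marginals, and so does the lattice condition \cite{KR}. By \eqref{e:FKG} and \eqref{e:dens}, the limit satisfies the lattice condition when pinned at any index $p\in\{0,\dots,k\}$. This means that $c_{ij}\ge0$ whenever $i,j\ne p$, which proves the claim for $k\ge2$. The case $k=1$ is clear.
\end{proof}

\section{Scaling limit on the Sierpi\'nski carpet}\label{s:carpet}

Let $K\subset[0,1]^2$ be the standard Sierpi\'nski carpet, $\nu$ its normalized Hausdorff measure, and $\cS_n$ the set of its $8^n$ cells of level $n$. Each cell $S$ is the part of $K$ in a closed triadic square, and $S^\circ$ denotes $S$ without the boundary of that square. The graph $\cG_n$ has vertex set $\cS_n$, two cells being adjacent when their squares share a side. We write $\cE_n(h)=|\nabla h|^2$ for its energy and $R_n$ for its effective resistance. For $x\in K$, fix a cell $[x]_n\in\cS_n$ containing $x$. Let $M_nf$ be the function on $\cS_n$ given by the $\nu$-averages of $f$. Functions on $\cS_n$ are also viewed as functions on $K$.

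We recall the facts on which we rely. There are $\rho>1$, $\gamma>0$ and a regular, strongly local Dirichlet form $(\cE_K,\cF)$ on $L^2(K,\nu)$, that of Brownian motion on $K$, with the following properties.
\begin{enumerate}
\item[(K1)] $R_n(S,S')\le C\rho^n(\operatorname{dist}(S,S')+3^{-n})^\gamma$ \cite{BB,KZ}.
\item[(K2)] $\cF$ consists of the $f\in C(K)$ for which $\sup_n\rho^n\cE_n(M_nf)$ is finite, and this supremum is comparable to $\cE_K(f)$. Moreover, $\rho^k\cE_k(M_kh)\le C\rho^n\cE_n(h)$ for $k\le n$ and $h:\cS_n\to\R$ \cite{KZ}; see also \cite{Shi}.
\item[(K3)] The energy measures of $\cE_K$ do not charge the boundaries of the triadic squares \cite{Hin}.
\item[(K4)] The form $\cE_K$ is invariant in the sense below. Up to a constant factor, it is the only non-zero, local, regular, conservative Dirichlet form that is invariant \cite[Theorem~1.2]{BBKT}.
\end{enumerate}
To define invariance, let $\pi_S:K\to S$ be the folding map of $S\in\cS_k$. It is the identity on $S$ and maps each cell of level $k$ isometrically onto $S$. Given a form $(\cE,\cF)$, put $\cF^S=\{g:g\circ\pi_S\in\cF\}$ and $\cE^S(g)=8^{-k}\cE(g\circ\pi_S)$. The form is invariant if, for every $k$:
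\begin{enumerate}
\item[(a)] $f|_S\in\cF^S$ for all $f\in\cF$ and $S\in\cS_k$;
\item[(b)] if $S,S'\in\cS_k$ and $\Theta$ is an isometry with $\Theta S=S'$, then every $g\in\cF^{S'}$ satisfies $g\circ\Theta\in\cF^S$ and $\cE^S(g\circ\Theta)=\cE^{S'}(g)$;
\item[(c)] $\cE(f)=\sum_{S\in\cS_k}\cE^S(f|_S)$ for all $f\in\cF$.
\end{enumerate}

Let $o=(0,0)$ and $o'=(1,1)$, and normalize $\cE_K$ so that the resistance between these points is $1$. The Gaussian free field $\Psi_K$ is the continuous centered Gaussian field on $K$ whose Cameron--Martin space is $\{f\in\cF:f(o)=0\}$, with squared norm $\cE_K$.

Fix an even potential $U$ satisfying \eqref{e:U}. Let $\varphi$ have the law \eqref{e:graph} on $\cG_n$, with $U_e=U$ and $\varphi_{[o]_n}=0$. Set
\[
s_n^2=\var\varphi_{[o']_n},\qquad\Phi_n(x)=s_n^{-1}\varphi_{[x]_n},\quad x\in K .
\]

\begin{thm}[Scaling limit]\label{T:carpet}
One has $s_n^2\asymp\rho^n$. As $n\to\infty$, the field $\Phi_n$ converges in law to $\Psi_K$ for the uniform topology.
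\end{thm}

Let $(L_t^x)$ be the local times of the diffusion associated with $\cE_K$, started at $o$, and let $\tau_r=\inf\{t:L^o_t>r\}$. The second Ray--Knight theorem \cite{EKMRS} states that $L_{\tau_r}+\frac12\Psi_K^2$, with independent summands, has the law of $\frac12(\Psi_K+\sqrt{2r})^2$. Theorem~\ref{T:carpet} therefore has the following immediate consequence. On $\Z^d$, the ratio appearing in it is the Laplace functional of the Poissonian occupation field constructed in \cite{DR}.

\begin{cor}[$r>0$, $0\le W\in C(K)$]
\[
\lim_n\frac{\E\exp\{-\frac12\int W(\Phi_n+\sqrt{2r})^2d\nu\}}{\E\exp\{-\frac12\int W\Phi_n^2\,d\nu\}}=\E\exp\Big\{-\int W(x)L^x_{\tau_r}\,\nu(dx)\Big\}.
\]
\end{cor}

\section{Preparations}\label{s:prep}

The proof of Theorem~\ref{T:carpet} needs three ingredients: a coupling, a description of subsequential limits, and the convergence of conditional covariances. From here on, constants may depend on the fixed sets and test functions under consideration, but not on $n$.

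\subsection{Changing the boundary values}
The first lemma holds on any graph.

\begin{lem}\label{L:couple}
Let $|\xi-\xi'|\le\ell$ on $Z$, and let $\zeta:V\to\R$ vanish on $Z$. There is a coupling $(\psi,\psi')$ of $\mu^\xi$ and $\mu^{\xi'}$ such that $w=\psi-\psi'$ satisfies $|w|\le\ell$ and $\E|\nabla(\zeta w)|^2\le\lambda^{-1}\ell^2|\nabla\zeta|^2$.
\end{lem}

\begin{proof}
Run the two Langevin dynamics in the height variables, with the same noise and the same initial values off $Z$. Their difference solves $\partial_tw=-\nabla^*a_t\nabla w$ off $Z$, for some conductances $a_t\in[\lambda,1]$. The maximum principle gives $|w|\le\ell$. On an edge with endpoints $x,y$ we have $\nabla w\,\nabla(\zeta^2w)=(\nabla(\zeta w))^2-w_xw_y(\nabla\zeta)^2$. Hence
\[
\frac12\frac d{dt}\sum_x\zeta_x^2w_x^2\le-\lambda|\nabla(\zeta w)|^2+\ell^2|\nabla\zeta|^2 .
\]
Any limit point of the time averages of the joint law is a coupling with the stated properties.
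\end{proof}

In particular,
\begin{equation}\label{e:lip}
\text{the gradient of }\xi\mapsto\E_{\mu^\xi}\langle f,\varphi\rangle\text{ has $\ell^1$-norm at most }\|f\|_1 .
\end{equation}

\subsection{Subsequential limits}

\begin{lem}\label{L:subseq}
One has $\E\max|\varphi|^2\le C\rho^n$ and $s_n^2\asymp\rho^n$. Every subsequence has a further subsequence along which $\rho^{-n/2}\varphi_{[\cdot]_n}$ converges in law, for the uniform topology, to a continuous centered Gaussian field $\Psi$. Its Cameron--Martin space is $\{f\in\cF:f(o)=0\}$, and the squared norm is the restriction of a regular conservative Dirichlet form $(\cE,\cF)$ with $c\,\cE_K\le\cE\le C\cE_K$.
\end{lem}

\begin{proof}
The field is centered because $U$ is even. The increment $\varphi_S-\varphi_{S'}$ is sub-Gaussian with variance parameter $R_n(S,S')/\lambda$. By (K1), chaining over the cells of levels $k\le n$ gives the bound on the maximum, and tightness with continuous limits.

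Let $\theta$ be a finitely supported signed measure on $K\setminus\{o\}$, and $\theta_n$ its image on $\cS_n$. Then $\rho^{-n}\langle\theta_n,G_n\theta_n\rangle$ is the maximum of $\langle\theta_n,h\rangle^2$ over all $h$ with $h([o]_n)=0$ and $\rho^n\cE_n(h)\le1$. We claim that its limit points are comparable, uniformly in $\theta$, to
\begin{equation}\label{e:dual}
\sup\big\{\langle\theta,f\rangle^2:\ f\in\cF,\ f(o)=0,\ \cE_K(f)\le1\big\}.
\end{equation}
For the lower bound, test with $M_nf-M_nf([o]_n)$ and use (K2). For the upper bound, note that by (K1) the maximizers converge uniformly, along subsequences, to some $f\in C(K)$. By (K2), $f\in\cF$ and $\cE_K(f)\le C$.

By regularity of $\cE_K$, \eqref{e:dual} is positive for $\theta\ne0$. Hence $s_n^2\asymp\rho^n$, and Proposition~\ref{P:gff} applies along a further subsequence to any finite set of points. Every limit $\Psi$ is therefore Gaussian, with $\var\langle\theta,\Psi\rangle$ comparable to \eqref{e:dual}. Comparable covariance kernels have the same reproducing kernel Hilbert space, with equivalent norms. This identifies the Cameron--Martin space. We extend its squared norm $\cE$ to $\cF$ by setting $\cE(f)=\cE(f-f(o))$.

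Finally, $\cE(f)$ is the supremum over finite sets $A\ni o$ of the inverse covariance form of $\Psi|_A$, evaluated at $f|_A-f(o)$. By \eqref{e:network} these forms are Markovian, and hence so is $\cE$.
\end{proof}

We now fix such a subsequence, along with $\Psi$ and $\cE$.

\subsection{Conditional covariances}
Let $O\subsetneq K$ be open and $Z=K\setminus O$. Let $\cF_O=\{f\in\cF:f=0\text{ on }Z\}$, and let $G_O$ be the reproducing kernel of $(\cF_O,\cE)$. Write $Z_n$ for the set of cells of level $n$ that meet $Z$. Let $\cov_n^O(\cdot,\cdot\,|\,\xi)$ be the covariance under the model \eqref{e:graph} on $\cG_n$ with boundary values $\xi|_{Z_n}$. It does not change when a constant is added to $\xi$.

\begin{lem}[$x,y\in O$]\label{L:cond}
$\rho^{-n}\,\E\cov_n^O(\varphi_{[x]_n},\varphi_{[y]_n}\,|\,\varphi)\to G_O(x,y)$.
\end{lem}

\begin{proof}
Subtracting the height at a point $z\in Z$, we may assume that $\varphi$ and $\Psi$ are pinned at $z$ rather than at $o$. Then $G_O$ is the conditional covariance of $\Psi$ given $\Psi|_Z$. By polarization it suffices to consider the conditional variance of $F=\langle\theta_n,\varphi\rangle$, for $\theta\ne0$ finitely supported in $O$.

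Let $A\subset Z$ be a finite $\varepsilon$-dense subset containing $z$, and $A_n$ its image in $\cS_n$. With $h=\E[F\,|\,\varphi|_{Z_n}]$,
\[
\E\var(F\,|\,\varphi|_{A_n})-\E\var(F\,|\,\varphi|_{Z_n})=\E\var(h\,|\,\varphi|_{A_n}).
\]
Apply \eqref{e:BL} to the model with boundary $A_n$. By \eqref{e:lip} and (K1), the right side is at most
\[
\lambda^{-1}\|\theta\|_1^2\max_{S\in Z_n}R_n(S,A_n)\le C\rho^n(\varepsilon+3^{-n})^\gamma .
\]
For fixed $A$, \eqref{e:dens} and dominated convergence show that $\rho^{-n}\E\var(F\,|\,\varphi|_{A_n})$ tends to $\var(\langle\theta,\Psi\rangle\,|\,\Psi|_A)$. Now let $A$ increase to a dense subset of $Z$.
\end{proof}

\section{Denouement}\label{s:end}

We show that the limiting form $\cE$ is local and inherits the local symmetries of the carpet. The second step is where the stability estimate of Lemma~\ref{L:stable} is needed.

\begin{lem}\label{L:local}
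The form $\cE$ is strongly local.
\end{lem}

\begin{proof}
Since $\cE(1)=0$, it is enough to show that $\cE(f_1,f_2)=0$ for non-zero $f_1,f_2\in\cF$ with disjoint supports. Choose open neighborhoods $O_1,O_2$ of these supports at positive distance from each other. Their union $O$ is not all of $K$, because $K$ is connected. For large $n$, the fields in $O_1$ and in $O_2$ are independent given the values on $Z_n$. Lemma~\ref{L:cond} thus gives $G_O(x,y)=0$ for $x\in O_1$ and $y\in O_2$.

It follows that $\cF_O$ is the orthogonal sum of the closed spans $\cF_j$ of $\{G_O(x,\cdot):x\in O_j\}$, $j=1,2$. As $f_1$ vanishes on $O_2$, it is orthogonal to $\cF_2$ and so lies in $\cF_1$. Likewise $f_2\in\cF_2$.
\end{proof}

\begin{lem}\label{L:inv}
Let $S,S'\in\cS_k$, let $\Theta$ be an isometry with $\Theta S=S'$, and let $O$ be open with $\overline O\subset S^\circ$. Then $G_O(x,y)=G_{\Theta O}(\Theta x,\Theta y)$ for $x,y\in O$. Equivalently, composition with $\Theta$ is an $\cE$-isometry from $\cF_{\Theta O}$ onto $\cF_O$.
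\end{lem}

\begin{proof}
Fix $\theta\ne0$ finitely supported in $O$. Let $F=\langle\theta_n,\varphi\rangle$ and $\mathsf V_n(\xi)=\cov_n^O(F,F\,|\,\xi)$. The map $\Theta$ induces a graph isomorphism between the level-$n$ cells of $S$ and those of $S'$. It preserves the interaction, since $U$ is even. Lemma~\ref{L:cond} holds for any choice of the cells $[x]_n$, by (K1). It is therefore enough to show that
\begin{equation}\label{e:goal}
\E\mathsf V_n(\varphi)-\E\mathsf V_n(\varphi\circ\Theta)=o(\rho^n).
\end{equation}

Consider the model on $\cG_n$ with boundary $Z_n$. The corresponding $m_n=|DF|$ satisfies $m_n^2\le C\rho^n$ by (K1). The first bound of Lemma~\ref{L:dipole} holds for all shifts of the potentials, so Lemma~\ref{L:stable} applies with $\delta=C/m_n$. Changing the boundary values by a function $g$ amounts to shifting the potentials by $\nabla g$. Hence, for all $\xi,g:\cS_n\to\R$,
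\begin{equation}\label{e:Vstab}
|\mathsf V_n(\xi+g)-\mathsf V_n(\xi)|\le C\omega(C/m_n)\,m_n^2\,\cE_n(g)^{1/2}\le\varepsilon_n\rho^n\,\cE_n(g)^{1/2},
\end{equation}
where $\varepsilon_n\to0$ does not depend on $\xi$ or $g$.

By regularity, there is $\zeta_0\in\cF$, compactly supported in $S^\circ$ and equal to $1$ near $\overline O$. Let $\zeta=M_n\zeta_0$, so that $\cE_n(\zeta)\le C\rho^{-n}$ by (K2). Let $B_n$ be the set of level-$n$ cells of $S$ touching the boundary of its square. For large $n$, the function $\zeta$ vanishes on $B_n$ and outside $S$, and it equals $1$ at every cell on which $\mathsf V_n$ depends.

Given their values on $B_n$, the fields $\varphi$ and $\varphi\circ\Theta$ on $S$ both follow the model \eqref{e:graph} with boundary $B_n$. Consider two sets of boundary values on $B_n$ that differ by at most $\ell$, and let $(\psi,\psi')$ be the coupling of Lemma~\ref{L:couple}. Since $\mathsf V_n(\psi)=\mathsf V_n(\psi'+\zeta(\psi-\psi'))$, the bound \eqref{e:Vstab} gives
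\[
|\E\mathsf V_n(\psi)-\E\mathsf V_n(\psi')|\le C\varepsilon_n\rho^n\cdot\ell\rho^{-n/2}.
\]
We apply this to the values of $\varphi$ and $\varphi\circ\Theta$ on $B_n$, with $\ell=2\max|\varphi|$, and take expectations. Lemma~\ref{L:subseq} yields $\E\ell\le C\rho^{n/2}$, and \eqref{e:goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:carpet}]
Let $\Gamma_f$ be the energy measure of $f\in\cF$ for $\cE$, normalized to have total mass $\cE(f)$. For strongly local forms, the inequality $\cE\le C\cE_K$ passes to energy measures (the domination principle, see \cite{Mos}). By Lemma~\ref{L:local} and (K3),
\begin{equation}\label{e:add}
\cE(f)=\sum_{S\in\cS_k}\Gamma_f(S^\circ)\qquad\text{for all }k .
\end{equation}

Let $g\in\cF$ be compactly supported in $S^\circ$. Let $\tilde f$ be the product of $f$ with a cutoff function in $\cF$, compactly supported in $S^\circ$ and equal to $1$ near the support of $g$. By strong locality,
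\[
\int g\,d\Gamma_f=\cE(\tilde f,\tilde fg)-\tfrac12\cE(\tilde f^2,g).
\]
All functions on the right belong to $\cF_O$ for some $O$ with $\overline O\subset S^\circ$. Lemma~\ref{L:inv} therefore implies, for $f,f'\in\cF$ and any isometry $\Theta$ from $S$ onto $S'$,
\begin{equation}\label{e:iso}
\Gamma_f(S^\circ)=\Gamma_{f'}(S'^\circ)\qquad\text{whenever }f=f'\circ\Theta\text{ on }S .
\end{equation}

We now verify that $\cE$ is invariant. The conditions on domains in (a) and (b) hold because $\cE$ has the same domain as $\cE_K$. For $g\in\cF^S$, \eqref{e:add} and \eqref{e:iso} give $\cE^S(g)=\Gamma_{g\circ\pi_S}(S^\circ)$. Using \eqref{e:iso} again, we obtain the identity in (b), as well as $\cE^S(f|_S)=\Gamma_f(S^\circ)$ for $f\in\cF$. Then (c) is \eqref{e:add}.

By (K4), $\cE$ is a constant multiple of $\cE_K$, so $\Psi$ has the law of $\sigma\Psi_K$ for some $\sigma>0$. Along our subsequence, $\rho^{-n}s_n^2\to\var\Psi(o')=\sigma^2$, and hence $\Phi_n$ converges in law to $\Psi_K$. The limit does not depend on the subsequence, which completes the proof.
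\end{proof}

\begin{rmk}\hfill
\begin{enumerate}
\item[(1)] The proof identifies the limit after normalization by $s_n$. It does not show that $\rho^{-n}s_n^2$ converges.
\item[(2)] On a general graph, Theorem~\ref{T:graph} determines the covariance only up to the factor $1/\lambda$, and no more can be expected when the potentials vary from edge to edge. The carpet enters only through the compactness and uniqueness statements (K1)--(K4).
\end{enumerate}
\end{rmk}

{\footnotesize
\begin{thebibliography}{99}\setlength{\itemsep}{-1pt}
\bibitem{AD} S.~Armstrong and P.~Dario. Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models. \emph{Electron. J. Probab.} 29, 2024.
\bibitem{AW} S.~Armstrong and W.~Wu. $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model. \emph{Comm. Pure Appl. Math.} 75, 2022.
\bibitem{BB} M.~T. Barlow and R.~F. Bass. On the resistance of the Sierpi\'nski carpet. \emph{Proc. Roy. Soc. London A} 431, 1990.
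\bibitem{BBKT} M.~T. Barlow, R.~F. Bass, T.~Kumagai and A.~Teplyaev. Uniqueness of Brownian motion on Sierpi\'nski carpets. \emph{J. Eur. Math. Soc.} 12, 2010.
\bibitem{BS} M.~Biskup and H.~Spohn. Scaling limit for a class of gradient fields with nonconvex potentials. \emph{Ann. Probab.} 39, 2011.
\bibitem{Bou} J.~Bourgain. On a homogenization problem. \emph{J. Stat. Phys.} 172, 2018.
\bibitem{BL} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.} 22, 1976.
\bibitem{BLL} H.~J. Brascamp, E.~H. Lieb and J.~L. Lebowitz. The statistical mechanics of anharmonic lattices. \emph{Bull. Inst. Internat. Statist.} 46, 1975.
\bibitem{Caf} L.~A. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214, 2000.
\bibitem{Cha} S.~Chatterjee. Fluctuations of eigenvalues and second order Poincar\'e inequalities. \emph{Probab. Theory Related Fields} 143, 2009.
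\bibitem{CS} M.~Cule and R.~Samworth. Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. \emph{Electron. J. Stat.} 4, 2010.
\bibitem{DR} J.-D. Deuschel and P.-F. Rodriguez. A Ray--Knight theorem for $\nabla\phi$ interface models and scaling limits. arXiv preprint, 2022.
\bibitem{EKMRS} N.~Eisenbaum, H.~Kaspi, M.~B. Marcus, J.~Rosen and Z.~Shi. A Ray--Knight theorem for symmetric Markov processes. \emph{Ann. Probab.} 28, 2000.
\bibitem{FK} A.~Frieze and R.~Kannan. Quick approximation to matrices and applications. \emph{Combinatorica} 19, 1999.
\bibitem{GOS} G.~Giacomin, S.~Olla and H.~Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. \emph{Ann. Probab.} 29, 2001.
\bibitem{GM} Y.~Gu and J.-C. Mourrat. Scaling limit of fluctuations in stochastic homogenization. \emph{Multiscale Model. Simul.} 14, 2016.
\bibitem{HS} B.~Helffer and J.~Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} 74, 1994.
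\bibitem{Hin} M.~Hino. Upper estimate of martingale dimension for self-similar fractals. \emph{Probab. Theory Related Fields} 156, 2013.
\bibitem{KR} S.~Karlin and Y.~Rinott. Classes of orderings of measures and related correlation inequalities I. \emph{J. Multivariate Anal.} 10, 1980.
\bibitem{Kla} B.~Klartag. A central limit theorem for convex sets. \emph{Invent. Math.} 168, 2007.
\bibitem{KK} T.~Kumagai and S.~Kusuoka. Homogenization on nested fractals. \emph{Probab. Theory Related Fields} 104, 1996.
\bibitem{KZ} S.~Kusuoka and X.~Y. Zhou. Dirichlet forms on fractals: Poincar\'e constant and resistance. \emph{Probab. Theory Related Fields} 93, 1992.
\bibitem{Mey} N.~G. Meyers. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. \emph{Ann. Scuola Norm. Sup. Pisa} 17, 1963.
\bibitem{Mil} J.~Miller. Fluctuations for the Ginzburg--Landau $\nabla\phi$ interface model on a bounded domain. \emph{Comm. Math. Phys.} 308, 2011.
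\bibitem{Mos} U.~Mosco. Composite media and asymptotic Dirichlet forms. \emph{J. Funct. Anal.} 123, 1994.
\bibitem{NS} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183, 1997.
\bibitem{Nol} J.~Nolen. Normal approximation for a random elliptic equation. \emph{Probab. Theory Related Fields} 159, 2014.
\bibitem{NPR} I.~Nourdin, G.~Peccati and G.~Reinert. Second order Poincar\'e inequalities and CLTs on Wiener space. \emph{J. Funct. Anal.} 257, 2009.
\bibitem{Shi} R.~Shimizu. Construction of $p$-energy and associated energy measures on Sierpi\'nski carpets. \emph{Trans. Amer. Math. Soc.} 377, 2024.
\bibitem{Woe} W.~Woess. \emph{Random Walks on Infinite Graphs and Groups}. Cambridge University Press, 2000.
\bibitem{Wu} W.~Wu. Local central limit theorem for gradient field models. arXiv preprint, 2022.
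\end{thebibliography}}
\end{document}
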